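\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\newtheorem{Example}[equation]{Example}
\newtheorem{Remark}[equation]{Remark}

\def\HH{\mathscr{H}}
\def\EE{\mathcal{E}}
\def\FF{\mathcal{F}}
\def\TT{\mathcal{T}}
\def\C{\mathbb{C}}
\def\D{\mathbb{D}}
\def\T{\mathbb{T}}
\def\ov{\overline}
\def\la{\lambda}
\def\db{\bar\partial}
\def\HS{\mathrm{HS}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[A two-sided reproducing kernel thesis]{A two-sided reproducing kernel thesis for spaces with a contractive backward shift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

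\begin{abstract}
We characterize the Carleson measures for every Hilbert space of analytic functions on the disk on which the backward shift is a contraction. It is enough to test the embedding on the reproducing kernels and its adjoint on the Cauchy kernels. We also show that the first test alone can fail to suffice for a de Branges--Rovnyak space $\HH(b)$ with non-extreme $b$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\HH\neq\{0\}$ be a Hilbert space of analytic functions on the open unit disk $\D$, with norm $\|\cdot\|_\HH$ and reproducing kernels $K_\la$, $\la\in\D$. We say that $\HH$ has a \emph{contractive backward shift} if the operator
$$Lf(z):=\frac{f(z)-f(0)}{z}$$
maps $\HH$ into itself with norm at most one. Our aim is to describe the Carleson measures for all such spaces.

The first example is the Hardy space $H^2$, whose kernels are the Cauchy kernels $k_\la(z)=(1-\bar\la z)^{-1}$. Next come the de Branges--Rovnyak spaces $\HH(b)$, where $b$ is in the unit ball of $H^\infty$, with kernels
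$$k^b_\la(z)=\frac{1-\ov{b(\la)}b(z)}{1-\bar\la z}$$
(see \cite{Sa}). When $b$ is inner these are the model spaces. More generally, one can take any space with a kernel of the form
\begin{equation}\label{rank}
K_\la(z)=\frac{1-\sum_j\ov{b_j(\la)}b_j(z)}{1-\bar\la z},\qquad \sum_j|b_j|^2\le1 .
\end{equation}
The theory of these spaces was developed by Aleman and Malman \cite{AM}. The smallest possible number of functions $b_j$ is called the \emph{rank}. Allowing it to be infinite brings in the Dirichlet space, its harmonically and superharmonically weighted versions, and the spaces normed by $\sum_n|\hat f(n)|^2/\beta_n$ with $(\beta_n)$ non-increasing.

Write $M_+(\D^-)$ for the finite positive Borel measures on the closed disk, and $\|\cdot\|_\mu$ for the norm of $L^2(\mu)$. Since $\mu$ may charge the unit circle $\T$, we adopt the definition used by Blandign\`eres, Fricain, Gaunard, Hartmann and Ross \cite{BFGHR}.

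\begin{Definition}
A measure $\mu\in M_+(\D^-)$ is a \emph{Carleson measure} for $\HH$ if every $f\in\HH$ has finite non-tangential limits $\mu$-almost everywhere on $\T$ and there is a constant $N$ with $\|f\|_\mu\le N\|f\|_\HH$ for all $f\in\HH$.
\end{Definition}

The \emph{reproducing kernel thesis} is the assertion that this inequality needs to be checked only for $f=K_\la$. It is true for $H^2$ \cite{Garnett}, and for the spaces $\HH(b)$ satisfying a connected level set condition \cite{BFM,Cohn,TV}. Nazarov and Volberg \cite{NV} showed that it fails for some inner $b$. In \cite[Section 5]{BFGHR} it was conjectured to hold whenever $b$ is a non-extreme point of the unit ball of $H^\infty$, that is, whenever $\log(1-|b|)$ is integrable on $\T$. This is not the case.

\begin{Theorem}\label{Counter}
There is a non-extreme outer function $b$, H\"older continuous on $\D^-$, and a measure $\mu\in M_+(\D^-)$ such that $\|k^b_\la\|_\mu\lesssim\|k^b_\la\|_{\HH(b)}$ for all $\la\in\D$, but $\mu$ is not a Carleson measure for $\HH(b)$. The measure can be taken to be carried by $\T$, or by $\D$.
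\end{Theorem}

Our main result says that the thesis becomes true, for all of the spaces above, once the adjoint of the embedding is tested as well.

\begin{Theorem}\label{Main}
Let $\HH$ have a contractive backward shift and let $\mu\in M_+(\D^-)$. Then the following assertions are equivalent:
\begin{enumerate}
\item The measure $\mu$ is a Carleson measure for $\HH$;
\item There is a constant $T$ such that, for all $\la\in\D$ and $0<r<1$,
\begin{equation}\label{test1}
\int|K_\la(rz)|^2\,d\mu(z)\le T^2K_\la(\la)
\end{equation}
and
\begin{equation}\label{test2}
\iint\frac{K_{rz}(rw)}{(1-\bar\la z)(1-\la\bar w)}\,d\mu(z)\,d\mu(w)\le T^2\int\frac{d\mu(z)}{|1-\bar\la z|^2}.
\end{equation}
\end{enumerate}
The best constants $N$ and $T$ satisfy $T/2\le N\le23\,T$.
\end{Theorem}

Because of the parameter $r$, no assumption about boundary values is needed. If $\mu$ has compact support in $\D$ one may simply take $r=1$ (Remark~\ref{compact}). Neither \eqref{test1} nor \eqref{test2} can be omitted (Section~\ref{examples}).

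The closest earlier result is due to Lacey, Sawyer, Shen, Uriarte-Tuero and Wick \cite{LSSUW}. Building on the two weight theorem for the Hilbert transform \cite{Hyt,Lacey,LSSU}, they characterized the Carleson measures for model spaces by an $A_2$ condition and two tests on arcs and Carleson windows. As explained in \cite{FHR}, their theorem also applies to $\HH(b)$. So in rank one, Theorem~\ref{Main} is a different solution of a problem which already has one. That approach uses a Clark measure to represent the space by Cauchy integrals of a scalar measure on $\T$, and this is a feature of rank one. Particular spaces of infinite rank, such as the Dirichlet space, have been treated by methods of positive potential theory \cite{ARS,Ste}. We know of no earlier criterion for the general space \eqref{rank}. Our proof uses none of these results, and its constants do not depend on the rank.

In fact the target space need not be an $L^2$ space. Theorem~\ref{Main} comes from the following result, applied to multiplication by $z$ on $L^2(\mu)$ and the vector $x=1$.

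\begin{Theorem}\label{Operator}
Let $\HH$ have a contractive backward shift, let $A$ be a contraction on a Hilbert space, and let $x$ be a vector in that space. For $f\in\HH$ and $0<r<1$ put $J_rf:=f(rA)x$. If
$$\|J_rK_\la\|\le T\|K_\la\|_\HH\quad\text{and}\quad\|J_r^*k_\la(A)x\|_\HH\le T\|k_\la(A)x\|$$
for all $\la\in\D$ and $0<r<1$, then $\|J_r\|\le23\,T$ for all $r$.
\end{Theorem}

When $\HH=H^2$ the first condition is already sufficient. This is the Weiss conjecture for contractions, proved by Jacob and Partington \cite{JP} and, in discrete time, by Harper \cite{Harper}. It contains Bonsall's theorem on Hankel operators \cite{Bonsall}. Wynn \cite{Wynn} showed that the weighted form of the Weiss conjecture is false for the weights $(n+1)^\alpha$, $-1<\alpha<0$, even for normal operators. Theorem~\ref{Operator} supplies the missing condition, for every contraction and every non-increasing weight.

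\begin{Corollary}\label{Weiss}
Let $\beta_0\ge\beta_1\ge\dots>0$, let $A$ be a contraction and let $x$ be a vector. The inequality
$$\sum_{n\ge0}\beta_n|\ip{g}{A^nx}|^2\lesssim\|g\|^2$$
holds for all $g$ if and only if it holds for the vectors $g=(I-\la A)^{-1}x$, $\la\in\D$, and
$$\Big\|\sum_{n\ge0}\beta_n\la^nA^nx\Big\|^2\lesssim\sum_{n\ge0}\beta_n|\la|^{2n},\qquad\la\in\D.$$
\end{Corollary}

A few words about the proof. We realize $J_r$ as a product of two Hankel operators with vector valued symbols. At each point of $\D$ we project onto a subspace of test functions, and we show that the Laplacian of the resulting error is a sum of diagonal terms and two paraproducts (Lemma~\ref{identity}). The use of Green's formula goes back to Uchiyama's lemma, as in \cite{PTW} and in Treil's proof of Bonsall's theorem \cite{Treil}. Splitting off paraproducts, and the convex function used to estimate them, come from \cite{NTV}. The test subspaces are infinite dimensional, and in general vector valued Carleson embeddings have constants which grow with the dimension \cite{CT,NPTV}. We avoid this by showing that the two scalar tests imply a Hilbert--Schmidt bound (Lemma~\ref{tests}).

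\section{Some reminders}

All Hilbert spaces are separable, and inner products are linear in the first variable. If $\HH$ has a contractive backward shift, then $\hat f(n)=(L^nf)(0)=\ip{f}{L^{*n}K_0}$. Consequently
\begin{equation}\label{resolvent}
K_\la=(I-\bar\la L^*)^{-1}K_0,\qquad (I-\la L)^{-1}Lf=\frac{f-f(\la)}{z-\la}.
\end{equation}

Let $m$ be normalized Lebesgue measure on $\T$ and let $\kappa_\la:=(1-|\la|^2)^{1/2}k_\la$, so that $|\kappa_\la|^2$ is the Poisson kernel. For a Hilbert space $\EE$, whose norm we write as $|\cdot|$, let $P_+$ be the orthogonal projection of $L^2(m;\EE)$ onto $H^2(\EE)$, and let $P_-=I-P_+$. Functions in the range of $P_-$ are extended to $\D$ by the Poisson integral, and the extensions are anti-analytic. We identify $\EE$ with the constant functions. For $\la\in\D$ we define an equivalent inner product on $H^2(\EE)$ by
$$\ip{h_1}{h_2}_\la:=\ip{h_1\kappa_\la}{h_2\kappa_\la}=\int_\T\ip{h_1(\zeta)}{h_2(\zeta)}\,|\kappa_\la(\zeta)|^2\,dm(\zeta),$$
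with norm $\|\cdot\|_\la$. It is a harmonic function of $\la$, it is the usual inner product when $\la=0$, and $\ip{h}{e}_\la=\ip{h(\la)}{e}$ for $e\in\EE$.

The symbols $\partial$ and $\db$ always denote the Wirtinger derivatives with respect to $\la$. Green's formula says that for $F\in C^2(\D)$ and $0<\rho<1$,
\begin{equation}\label{green}
\int_\T F(\rho\zeta)\,dm(\zeta)-F(0)=\frac2\pi\int_{|\la|<\rho}\partial\db F\,\log\frac{\rho}{|\la|}\,dA(\la),
\end{equation}
where $dA$ is area measure. For $a\in\D$ put
$$dG_a(\la):=\frac2\pi\log\Big|\frac{1-\bar a\la}{\la-a}\Big|\,dA(\la).$$
From \eqref{green} and conformal invariance, if $\partial\db F\ge0$ and $F(\la)\le\|h\|_\la^2$ on $\D$, then
\begin{equation}\label{riesz}
\int_\D\partial\db F\,dG_a\le\|h\|_a^2-F(a).
\end{equation}

Finally, for a finite complex measure $\nu$ on $\T$ let $C\nu(\la):=\int(1-\la\bar\zeta)^{-1}d\nu(\zeta)$. Poltoratski's theorem \cite{Pol} (see also \cite[Chapter 10]{CRM}) states that if $\nu\ge0$ is non-zero and $\phi\in L^1(\nu)$, then $C(\phi\nu)/C\nu$ has finite non-tangential limits $\nu$-almost everywhere, and these equal $\phi$ almost everywhere for the singular part of $\nu$. It follows that $C\eta/C\nu$ has finite non-tangential limits $\nu$-almost everywhere for \emph{every} finite complex measure $\eta$. Indeed, divide numerator and denominator by $C(\nu+|\eta|)$. Both quotients then have limits, and the limit of the denominator is non-zero $\nu$-almost everywhere.

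\section{A first observation about Carleson measures}

We begin by disposing of boundary values. For model spaces, the fact that an embedding inequality forces their existence is due to Aleksandrov \cite{Alek}, and we use the same idea.

\begin{Proposition}\label{boundary}
Let $\HH$ have a contractive backward shift, let $\mu\in M_+(\D^-)$, and define $J_r:\HH\to L^2(\mu)$ by $J_rf(z)=f(rz)$. Then $\mu$ is a Carleson measure for $\HH$ if and only if $\sup_r\|J_r\|<\infty$. In this case the best constant $N$ satisfies $N\le\sup_r\|J_r\|\le2N$.
\end{Proposition}

\begin{proof}
Suppose that $\mu$ is a Carleson measure. Since $z^nL^nf=f-\sum_{j<n}\hat f(j)z^j$, we have, $\mu$-almost everywhere,
$$f(rz)=f(z)-(1-r)\sum_{n\ge1}r^{n-1}z^n(L^nf)(z).$$
Hence $\|J_r\|\le2N$.

Conversely, suppose that $\sup_r\|J_r\|<\infty$. By Fatou's lemma, we only need to prove that each $f\in\HH$ has non-tangential limits almost everywhere for $\nu:=\mu|\T$, which we may assume is non-zero. Choose $r_j\to1$ so that the operators $J_{r_j}$, viewed as maps into $L^2(\nu)$, converge in the weak operator topology to some $J$. Let $f_\la:=(I-\la L)^{-1}Lf$. By \eqref{resolvent}, $(r\zeta-\la)f_\la(r\zeta)=f(r\zeta)-f(\la)$, and so $(\zeta-\la)Jf_\la=Jf-f(\la)$. Divide by $1-\la\bar\zeta$ and integrate with respect to $\nu$ to get
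$$\ip{(I-\la L)^{-1}Lf}{J^*\bar\zeta}=C\big((Jf)\nu\big)(\la)-f(\la)\,C\nu(\la).$$
The contraction $L$ has a unitary dilation, so the left side is the Cauchy integral of a finite measure. Thus $f=C\eta/C\nu$ for some finite measure $\eta$, and Poltoratski's theorem applies.
\end{proof}

\section{Products of Hankel operators}

The results of the introduction will be deduced from the following estimate, in which the two spaces play symmetric roles.

\begin{Theorem}\label{Core}
Let $B$ and $A$ be operators of norm less than one on Hilbert spaces $\EE$ and $\FF$, let $y\in\EE$ and $x\in\FF$, and define $X:\EE\to\FF$ by
$$X:=\sum_{n\ge0}\ip{\,\cdot\,}{B^ny}\,A^nx .$$
Suppose that, for all $\la\in\D$,
\begin{align*}
\|X(I-\la B)^{-1}y\|&\le T\|(I-\la B)^{-1}y\|,\\
\|X^*(I-\la A)^{-1}x\|&\le T\|(I-\la A)^{-1}x\|.
\end{align*}
Then $\|X\|\le23\,T$.
\end{Theorem}

The hypotheses of this theorem are in force in this section and the next. We may assume that $x$ and $y$ are non-zero.

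We first pass to the usual functional model. The formula
$$(\iota_Be)(z):=(I-B^*B)^{1/2}(I-zB)^{-1}e$$
defines an isometry of $\EE$ into $H^2(\EE)$ which intertwines $B$ with the backward shift. Define $\iota_A$ in the same way, and put
$$\Phi:=z\,\iota_By\in H^2(\EE),\qquad\Psi:=z\,\iota_Ax\in H^2(\FF).$$
These functions are non-constant and analytic in a neighborhood of $\D^-$. For $h\in H^2(\EE)$ and $g\in H^2(\FF)$ define the scalar functions
$$\check h=H_\Phi h:=P_-\big(\ip{h(\cdot)}{\Phi(\cdot)}\big),\qquad \check g=H_\Psi g:=P_-\big(\ip{g(\cdot)}{\Psi(\cdot)}\big).$$
The coefficient of $\bar z^{\,n+1}$ in $\check h$ is $\ip{z^{n+1}h}{\Phi}=\ip{h}{\iota_BB^ny}$. Therefore
$$Y:=H_\Psi^*H_\Phi=\iota_AX\iota_B^*.$$
So $\|Y\|=\|X\|$, and $Y$ is a Hilbert--Schmidt operator. Put
$$y_\la:=(1-|\la|^2)^{1/2}\,\frac{\Phi-\Phi(\la)}{z-\la},\qquad x_\la:=(1-|\la|^2)^{1/2}\,\frac{\Psi-\Psi(\la)}{z-\la}.$$
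These are multiples of $\iota_B(I-\la B)^{-1}y$ and $\iota_A(I-\la A)^{-1}x$, so our hypotheses read
$$\|Yy_\la\|\le T\|y_\la\|,\qquad\|Y^*x_\la\|\le T\|x_\la\|.$$
We will also need the positive functions
$$U(\la):=\|y_\la\|^2=\|\Phi-\Phi(\la)\|_\la^2=\|\Phi\|_\la^2-|\Phi(\la)|^2,\qquad V(\la):=\|x_\la\|^2 .$$
Interchanging $\Phi$ and $\Psi$ replaces $Y$ by $Y^*$. Each of the lemmas below therefore has a symmetric version, which we will use without further comment.

\begin{Lemma}\label{tests}
Let $(e_j)$ be an orthonormal basis of $\EE$. For every $\la\in\D$,
\begin{enumerate}
\item $U(\la)V(\la)\le4T^2$;
\item $\sum_j\|Y(e_j\kappa_\la)\|^2\le T^2$;
\item $\|Y((\Phi-\Phi(\la))\kappa_\la)\|^2\le T^2U(\la)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Fix $\la$, and let $M$ denote multiplication by $\theta:=(z-\la)/(1-\bar\la z)$ on either of the two Hardy spaces. It is an isometry, and $P:=I-MM^*$ is the orthogonal projection onto $\EE\kappa_\la$ (or $\FF\kappa_\la$).

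The function $\theta\check h$ is orthogonal to $\theta H^2$, so $P_+(\theta\check h)$ is a multiple of $\kappa_\la$. Since $\bar\theta\kappa_\la=(1-|\la|^2)^{1/2}/(z-\la)$ is orthogonal to $H^2$, the coefficient is $\ip{\check h}{\bar\theta\kappa_\la}=\ip{h}{y_\la}$. We also have $P_-(\theta\check h)=H_\Phi Mh$. Thus
$$\theta\check h=H_\Phi Mh+\ip{h}{y_\la}\kappa_\la,$$
and similarly for $g$. Taking the inner product of these two orthogonal decompositions gives
\begin{equation}\label{stein}
M^*YM=Y-\ip{\,\cdot\,}{y_\la}\,x_\la .
\end{equation}
Now compute Hilbert--Schmidt norms:
$$\delta:=\|Y\|_\HS^2-\|M^*YM\|_\HS^2=2\Re\ip{Yy_\la}{x_\la}-UV\le2T\sqrt{UV}-UV\le T^2 .$$
Since $\|M^*YM\|_\HS^2\le\|YM\|_\HS^2=\|Y\|_\HS^2-\|YP\|_\HS^2$, we have $\|YP\|_\HS^2\le\delta$, and in the same way $\|PY\|_\HS^2\le\delta$. This proves (2). It also shows that $\delta\ge0$, which gives (1).

For (3), note that $(\Phi-\Phi(\la))\kappa_\la=My_\la$. By \eqref{stein},
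\begin{align*}
\|YMy_\la\|^2&=\|M^*YMy_\la\|^2+\|PYMy_\la\|^2\\
&\le\|Yy_\la-Ux_\la\|^2+\delta U=\|Yy_\la\|^2\le T^2U.\qedhere
\end{align*}
\end{proof}

Our spaces of test functions will be
$$\TT_\Phi:=\EE+\C\Phi\subset H^2(\EE),\qquad\TT_\Psi:=\FF+\C\Psi\subset H^2(\FF).$$
We localize the form of $Y$ at the point $\la$ by setting
$$u_\la(h,g):=\ip{Y(h\kappa_\la)}{g\kappa_\la}.$$
If $\tau=e+c(\Phi-\Phi(\la))\in\TT_\Phi$, then $\|\tau\|_\la^2=|e|^2+|c|^2U(\la)$. So parts (2) and (3) of the lemma give
\begin{equation}\label{ubound}
|u_\la(\tau,g)|\le\sqrt2\,T\,\|\tau\|_\la\|g\|_\la,\qquad\tau\in\TT_\Phi,\ g\in H^2(\FF).
\end{equation}

\begin{Lemma}\label{local}
Let $h\in H^2(\EE)$ and $g\in H^2(\FF)$. Then
\begin{equation}\label{cov}
u_\la(h,g)=\int_\T\check h\,\ov{\check g}\,|\kappa_\la|^2\,dm-\check h(\la)\ov{\check g(\la)},
\end{equation}
and hence
\begin{equation}\label{lapu}
\partial\db\,u_\la(h,g)=-\db\check h\;\ov{\db\check g}.
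\end{equation}
Moreover, with the anti-analytic $\FF$-valued function $\gamma_h:=P_-(\check h\Psi)$,
\begin{equation}\label{rep}
Y(h\kappa_\la)=\big(Yh-\check h(\la)\Psi+\gamma_h(\la)\big)\kappa_\la .
\end{equation}
\end{Lemma}

\begin{proof}
We have $H_\Phi(h\kappa_\la)=P_-(\check h\kappa_\la)=(\check h-\check h(\la))\kappa_\la$, and likewise for $g$. This gives \eqref{cov}, in which the first term is harmonic, and so also \eqref{lapu}. Since $(\check h-\check h(\la))\kappa_\la$ is orthogonal to $H^2$, we may also write
$$u_\la(h,g)=\int_\T(\check h-\check h(\la))\,\ip{\Psi}{g}\,|\kappa_\la|^2\,dm .$$
Here $\check h\Psi=P_+(\check h\Psi)+\gamma_h=Yh+\gamma_h$. The function $\ip{\gamma_h}{g}$ is anti-analytic, so its Poisson integral is $\ip{\gamma_h(\la)}{g(\la)}=\ip{\gamma_h(\la)}{g}_\la$. Thus $u_\la(h,g)=\ip{Yh-\check h(\la)\Psi+\gamma_h(\la)}{g}_\la$ for every $g$, which is \eqref{rep}.
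\end{proof}

\section{The main estimate}

For $h\in H^2(\EE)$ let $h^\la$ be the orthogonal projection of $h$ onto $\TT_\Phi$ with respect to $\ip{\cdot}{\cdot}_\la$. Explicitly,
\begin{equation}\label{proj}
h^\la=h(\la)+\varphi(\la)\big(\Phi-\Phi(\la)\big),
\end{equation}
where
$$\varphi:=Z/U,\qquad Z(\la):=\ip{h}{\Phi}_\la-\ip{h(\la)}{\Phi(\la)}.$$
For $g\in H^2(\FF)$ we define $g^\la=g(\la)+\psi(\la)(\Psi-\Psi(\la))\in\TT_\Psi$ in the same way. The map $\la\mapsto h^\la$ is smooth, with values in $\TT_\Phi$, and
\begin{equation}\label{dbar}
\db h^\la=\db\varphi\cdot\big(\Phi-\Phi(\la)\big)
\end{equation}
is orthogonal to the constants for $\ip{\cdot}{\cdot}_\la$. For smooth functions $t_1,t_2$ of $\la$ with values in the same Hardy space we write
$$\ip{\nabla t_1}{\nabla t_2}_\la:=\ip{\partial t_1}{\partial t_2}_\la+\ip{\db t_1}{\db t_2}_\la,\qquad\|\nabla t_1\|_\la^2:=\ip{\nabla t_1}{\nabla t_1}_\la .$$

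We will have to differentiate expressions in which both a sesquilinear form and its arguments depend on $\la$. For a smooth family of bounded sesquilinear forms $v=v_\la$, let $v^*(s,t):=\ov{v(t,s)}$, and put
$$D_v(t;\sigma):=(\partial v)(\db t,\sigma)+(\db v)(\partial t,\sigma)+v(\partial\db t,\sigma).$$
For smooth functions $t$ and $s$, the Leibniz rule gives
\begin{equation}\label{leibniz}
\begin{split}
\partial\db\,[v(t,s)]={}&(\partial\db v)(t,s)+v(\partial t,\partial s)+v(\db t,\db s)\\
&+D_v(t;s)+\ov{D_{v^*}(s;t)}.
\end{split}
\end{equation}
Let $q$ denote the harmonic family of forms $\ip{\cdot}{\cdot}_\la$. For fixed $\tau\in\TT_\Phi$ we have $q(h^\la,\tau)=q(h,\tau)$ for all $\la$. Applying $\db$, and then $\partial\db$, to this identity we obtain
\begin{gather}
(\db q)(h,\tau)=(\db q)(h^\la,\tau)+q(\db h^\la,\tau),\label{first}\\
D_q(h^\la;\tau)=0.\label{second}
\end{gather}

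\begin{Lemma}\label{square}
For $h\in H^2(\EE)$ and $a\in\D$,
$$\int_\D\|\nabla h^\la\|_\la^2\,dG_a(\la)\le\|h-h^a\|_a^2 .$$
\end{Lemma}

\begin{proof}
By \eqref{leibniz} and \eqref{second}, the function $F(\la)=\|h^\la\|_\la^2$ satisfies $\partial\db F=\|\nabla h^\la\|_\la^2$. Since $F(\la)\le\|h\|_\la^2$, we can apply \eqref{riesz}.
\end{proof}

Part (1) of the next lemma is a form of Uchiyama's lemma. Part (2) is a weighted version of it.

\begin{Lemma}\label{uchiyama}
Let $\nu:\D\to[0,\infty]$ be lower semicontinuous, let $c>0$, and let $h\in H^2(\EE)$.
\begin{enumerate}
\item If $\int\nu\,dG_a\le c$ for all $a\in\D$, then $\int|h|^2\nu\,dG_a\le4c\|h\|_a^2$ for all $a\in\D$.
\item If $\int\nu\,dG_a\le c\,U(a)$ for all $a\in\D$, then $\int|\varphi|^2\nu\,dG_0\le4c\|h\|^2$, where $\varphi$ is as in \eqref{proj}.
\end{enumerate}
\end{Lemma}

\begin{proof}
By monotone convergence we may assume that $\nu$ is smooth and has compact support. Then $p(a):=c^{-1}\int\nu\,dG_a$ is smooth and non-negative, and $\partial\db p=-\nu/c$. If $R$ is a smooth scalar or vector valued function, $W$ is a smooth positive function, and $\xi=R/W$, then the convexity of $(R,W)\mapsto|R|^2/W$ gives
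\begin{equation}\label{convex}
\partial\db\,\frac{|R|^2}{W}\ge2\Re\ip{\partial\db R}{\xi}-|\xi|^2\,\partial\db W .
\end{equation}

For (1), take $R=h$ and $W=1+p\le2$. The right side of \eqref{convex} is at least $|h|^2\nu/(4c)$. Since $|h(\la)|^2/W(\la)\le\|h\|_\la^2$, the result follows from \eqref{riesz}.

For (2), take $R=Z$ and $W=U+p\le2U$, so that $|\xi|\ge|\varphi|/2$. We have $\partial\db Z=-\ip{h'}{\Phi'}$ and $\partial\db W=-|\Phi'|^2-\nu/c$. By \eqref{convex},
$$\partial\db\Big(|h|^2+\frac{|Z|^2}{W}\Big)\ge|h'-\xi\Phi'|^2+\frac{|\xi|^2\nu}{c}\ge\frac{|\varphi|^2\nu}{4c}.$$
At the point $\la$, the function in parentheses is at most
$$|h(\la)|^2+|\varphi(\la)|^2U(\la)=\|h^\la\|_\la^2\le\|h\|_\la^2,$$
so \eqref{riesz} applies once more.
\end{proof}

We now estimate the paraproducts. For $\tau\in\TT_\Phi$ and $\sigma\in\TT_\Psi$ put
$$Q_\la(\tau):=\|\nabla(Y\tau)^\la\|_\la,\qquad Q^*_\la(\sigma):=\|\nabla(Y^*\sigma)^\la\|_\la .$$
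The derivatives here are taken with $\tau$ and $\sigma$ held fixed. In particular, $Q_\la(h^\la)$ means that we first differentiate and only then substitute $\tau=h^\la$.

\begin{Lemma}\label{para}
For $h\in H^2(\EE)$,
$$\int_\D Q_\la(h^\la)^2\,dG_0(\la)\le64\,T^2\|h\|^2 .$$
\end{Lemma}

\begin{proof}
Fix $\tau\in\TT_\Phi$ and $a\in\D$. The function $\check\tau(a)\Psi-\gamma_\tau(a)$ belongs to $\TT_\Psi$. So by \eqref{rep}, the distance from $Y\tau$ to $\TT_\Psi$ in the norm $\|\cdot\|_a$ is at most $\|Y(\tau\kappa_a)\|$. Lemma~\ref{square} now gives
\begin{equation}\label{pot}
\int_\D Q_\la(\tau)^2\,dG_a(\la)\le\|Y(\tau\kappa_a)\|^2 .
\end{equation}
Define the lower semicontinuous functions
$$\nu_1(\la):=\sum_jQ_\la(e_j)^2,\qquad\nu_2(\la):=Q_\la\big(\Phi-\Phi(\la)\big)^2 .$$
Since $Q_\la(\tau)$ is the norm of a bounded linear function of $\tau$, we have $Q_\la(e)\le|e|\,\nu_1(\la)^{1/2}$ for $e\in\EE$. By \eqref{pot} and Lemma~\ref{tests}(2),
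$$\int\nu_1\,dG_a\le T^2,\qquad a\in\D.$$
To estimate $\nu_2$, write
$$\nu_2(\la)^{1/2}\le Q_\la\big(\Phi-\Phi(a)\big)+|\Phi(\la)-\Phi(a)|\,\nu_1(\la)^{1/2}.$$
The norm of the first term in $L^2(G_a)$ is at most $T\,U(a)^{1/2}$, by \eqref{pot} and Lemma~\ref{tests}(3). That of the second is at most $2T\,U(a)^{1/2}$, by Lemma~\ref{uchiyama}(1) applied to the function $\Phi-\Phi(a)$. Hence
$$\int\nu_2\,dG_a\le9T^2U(a),\qquad a\in\D.$$
Finally, \eqref{proj} gives $Q_\la(h^\la)\le|h|\,\nu_1^{1/2}+|\varphi|\,\nu_2^{1/2}$. By Lemma~\ref{uchiyama}, the norm of the right side in $L^2(G_0)$ is at most $2T\|h\|+6T\|h\|$.
\end{proof}

Here is the identity on which the proof rests.

\begin{Lemma}\label{identity}
Let $h\in H^2(\EE)$ and $g\in H^2(\FF)$, write $t=h^\la$ and $s=g^\la$, and put
$$F(\la):=u_\la(t,s)-u_\la(h,g).$$
Then
$$\partial\db F=UV\,\db\varphi\,\ov{\db\psi}+u_\la(\partial t,\partial s)+u_\la(\db t,\db s)+\Pi_1+\Pi_2,$$
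where
$$\Pi_1:=\ip{\nabla t}{\nabla(Y^*\sigma)^\la}_\la\Big|_{\sigma=s},\qquad\Pi_2:=\ip{\nabla(Y\tau)^\la}{\nabla s}_\la\Big|_{\tau=t}.$$
\end{Lemma}

\begin{proof}
Fix a point of $\D$. All derivatives below are evaluated there, and $\tau\in\TT_\Phi$, $\sigma\in\TT_\Psi$ denote the values of $t$ and $s$ at that point, regarded as fixed vectors. Put
$$\alpha_0:=\db\check\tau,\qquad\alpha_1:=U\db\varphi,\qquad\beta_0:=\db\check\sigma,\qquad\beta_1:=V\db\psi .$$
By \eqref{dbar}, $\alpha_1=q(\db t,\Phi)$. The harmonic function $q(h,\Phi)$ differs from $\check h$ by an analytic function, so $(\db q)(h,\Phi)=\db\check h$. Likewise $(\db q)(\tau,\Phi)=\alpha_0$. Thus \eqref{first}, with $\Phi$ as the second argument, says that $\db\check h=\alpha_0+\alpha_1$. In the same way $\db\check g=\beta_0+\beta_1$. By \eqref{lapu},
\begin{equation}\label{two}
(\partial\db u)(\tau,\sigma)=-\alpha_0\bar\beta_0,\qquad(\partial\db u)(h,g)=-(\alpha_0+\alpha_1)(\bar\beta_0+\bar\beta_1).
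\end{equation}

Next we compute $D_u(t;\sigma)$. By the symmetric version of \eqref{rep}, for all $\tau'\in\TT_\Phi$ and all $\la\in\D$ we have $u_\la(\tau',\sigma)=\ip{\tau'}{n(\la)}_\la$, where
$$n(\la):=(Y^*\sigma)^\la-\check\sigma(\la)\Phi+\gamma(\la)\in\TT_\Phi$$
and $\gamma=P_-(\check\sigma\Phi)$ takes its values in $\EE$. Differentiating with $\tau'$ fixed gives
\begin{align*}
(\partial u)(\tau',\sigma)&=(\partial q)(\tau',n)+q(\tau',\db n),\\
(\db u)(\tau',\sigma)&=(\db q)(\tau',n)+q(\tau',\partial n).
\end{align*}
The derivatives of $t$ lie in $\TT_\Phi$, so
$$D_u(t;\sigma)=D_q(t;n)+q(\db t,\db n)+q(\partial t,\partial n).$$
The first term vanishes by \eqref{second}. Since $\check\sigma$ and $\gamma$ are anti-analytic,
$$\partial n=\partial(Y^*\sigma)^\la,\qquad\db n=\db(Y^*\sigma)^\la-\beta_0\Phi+\db\gamma .$$
Moreover $q(\db t,\db\gamma)=0$, because $\db t$ is orthogonal to the constants. Therefore
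$$D_u(t;\sigma)=\Pi_1-\alpha_1\bar\beta_0,$$
and by symmetry $\ov{D_{u^*}(s;\tau)}=\Pi_2-\alpha_0\bar\beta_1$. Substitute these two formulas and \eqref{two} into \eqref{leibniz}. The terms $\alpha_0\bar\beta_0$, $\alpha_1\bar\beta_0$ and $\alpha_0\bar\beta_1$ cancel, and the remaining term $\alpha_1\bar\beta_1$ equals $UV\,\db\varphi\,\ov{\db\psi}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Core}]
Let $\|h\|=\|g\|=1$, and keep the notation of Lemma~\ref{identity}. By \eqref{dbar} and Lemma~\ref{tests}(1),
$$UV|\db\varphi|\,|\db\psi|=\sqrt{UV}\,\|\db t\|_\la\|\db s\|_\la\le2T\|\nabla t\|_\la\|\nabla s\|_\la .$$
Together with \eqref{ubound}, this gives
$$|\partial\db F|\le(2+\sqrt2)\,T\,\|\nabla t\|_\la\|\nabla s\|_\la+\|\nabla t\|_\la\,Q^*_\la(s)+Q_\la(t)\,\|\nabla s\|_\la .$$
Lemmas~\ref{square} and~\ref{para} and the Cauchy--Schwarz inequality now show that
$$\int_\D|\partial\db F|\,dG_0\le(18+\sqrt2)\,T .$$

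By \eqref{ubound} again, $|u_\la(t,s)|\le\sqrt2\,T\|h\|_\la\|g\|_\la$. The functions $\|h\|_\la^2$ and $\|g\|_\la^2$ are harmonic and equal $1$ at the origin. So $|u_\la(t,s)|$ is at most $\sqrt2\,T$ at $\la=0$, and so is its mean over each circle $|\la|=\rho$. By \eqref{cov}, the mean of $u_\la(h,g)$ over that circle tends to zero as $\rho\to1$. Green's formula \eqref{green} thus yields $|F(0)|\le(18+2\sqrt2)T$. We conclude that
$$|\ip{Yh}{g}|=|u_0(h^0,g^0)-F(0)|\le(18+3\sqrt2)\,T\le23\,T.\qedhere$$
\end{proof}

\section{Direct embeddings}

It is now a short step to the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{Operator}]
For $0<r<1$ we have
$$J_{r^2}f=\sum_{n\ge0}\ip{f}{(rL^*)^nK_0}\,(rA)^nx .$$
This is the operator $X$ of Theorem~\ref{Core} for the operators $rL^*$, $rA$ and the vectors $K_0$, $x$. By \eqref{resolvent}, the corresponding test vectors are $K_{r\bar\la}$ and $k_{r\bar\la}(A)x$. Hence $\|J_{r^2}\|\le23\,T$.
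\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Let $A$ be multiplication by $z$ on $L^2(\mu)$ and let $x=1$. Then $J_rf(z)=f(rz)$, $k_\la(A)x=k_\la$, and $J_r^*g=\int g(z)K_{rz}\,d\mu(z)$. The left sides of \eqref{test1} and \eqref{test2} are $\|J_rK_\la\|_\mu^2$ and $\|J_r^*k_\la\|_\HH^2$. Thus the best constant $T$ satisfies $T\le\sup_r\|J_r\|\le23\,T$, by Theorem~\ref{Operator}. Now apply Proposition~\ref{boundary}.
\end{proof}

\begin{Remark}\label{compact}
If $\|A\|<1$, it is enough to assume the two conditions of Theorem~\ref{Operator} for the bounded operator $Jf=f(A)x$ itself. Indeed, for $\|A\|<\rho<1$, this operator is the $X$ of Theorem~\ref{Core} for $\rho L^*$ and $A/\rho$. As $\rho\to1$, the vectors $k_\la(A/\rho)x$ tend to $k_\la(A)x$ uniformly in $\la$, and their norms are at least $\|x\|/2$. So the testing constant is at most $T+o(1)$, and $\|J\|\le23\,T$.

In particular, one may take $r=1$ in Theorem~\ref{Main} when $\mu$ has compact support in $\D$. By monotone convergence, a measure carried by $\D$ is then a Carleson measure if and only if $\|K_\la\|_\mu\lesssim\|K_\la\|_\HH$ for all $\la$, and \eqref{test2} holds with $r=1$, uniformly, for the restrictions of $\mu$ to the disks $|z|\le\rho$, $\rho<1$.
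\end{Remark}

\begin{proof}[Proof of Corollary \ref{Weiss}]
Let $\HH$ be the space with $\|f\|_\HH^2=\sum_n|\hat f(n)|^2/\beta_n$. Its backward shift is contractive, and $K_\la(z)=\sum_n\beta_n\bar\la^nz^n$. We have
$$\|J_r^*g\|_\HH^2=\sum_n\beta_nr^{2n}|\ip{g}{A^nx}|^2,\qquad J_rK_\la=\sum_n\beta_n(r\bar\la)^nA^nx .$$
The first quantity increases with $r$, and so does $\|K_{r\la}\|_\HH$. Therefore the inequality for all $g$ is equivalent to $\sup_r\|J_r\|<\infty$, and the two conditions of the corollary are equivalent to those of Theorem~\ref{Operator}.
\end{proof}

\section{Examples}\label{examples}

We now show that both conditions in Theorem~\ref{Main} are needed. The construction is related to the Cantor set example of Lacey, Sawyer and Uriarte-Tuero \cite{LSU}.

Let $E\subset\T$ and $\mu$ be the images under $t\mapsto e^{it}$ of the middle thirds Cantor set in $[0,1]$ and of the Cantor measure. Let $d=\log2/\log3$ and $\alpha=1-d$. Every disk of radius $t$ has $\mu$-measure $O(t^d)$. Put
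$$\Delta(z):=\operatorname{dist}(z,E),\qquad w:=\Delta^\alpha|\T,\qquad\Gamma(z):=\int_\T\frac{\zeta+z}{\zeta-z}\,w(\zeta)\,dm(\zeta).$$
Since $w$ is H\"older continuous of order $\alpha\in(0,1)$, Privalov's theorem shows that the same is true of $\Gamma$ on $\D^-$. Note that $\Re\Gamma=0$ on $E$.

\begin{Lemma}\label{cantor}
For $\la\in\D$ and $0<r\le1$,
\begin{equation}\label{upper}
\int\Big|\frac{\Gamma(r\xi)+\ov{\Gamma(\la)}}{1-r\bar\la\xi}\Big|^2d\mu(\xi)\lesssim\frac{\Re\Gamma(\la)}{1-|\la|^2}.
\end{equation}
On the other hand,
\begin{equation}\label{diverge}
\int_{\T\setminus E}|C\mu|^2\,w\,dm=\infty .
\end{equation}
\end{Lemma}

\begin{proof}
For $\xi\in E$, both $1-r$ and $|\xi-\la|/2$ are at most $|1-r\bar\la\xi|$. Hence
$$|\Gamma(r\xi)+\ov{\Gamma(\la)}|\le|\Gamma(r\xi)-\Gamma(\xi)|+|\Gamma(\la)-\Gamma(\xi)|\lesssim|1-r\bar\la\xi|^\alpha .$$
The left side of \eqref{upper} is therefore at most a constant times
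$$\int\frac{d\mu(\xi)}{|\xi-\la|^{2d}}\lesssim\sum_{j\ge0}\big(2^j\Delta(\la)\big)^{-d}\lesssim\Delta(\la)^{-d}.$$
Every arc contains a subarc whose length and distance from $E$ are at least a fixed fraction of its own length. It follows that $w\gtrsim\Delta(\la)^\alpha$ on a fixed proportion of an arc of length $1-|\la|$ closest to $\la$. So $\Re\Gamma(\la)\gtrsim\Delta(\la)^\alpha$. Since $1-|\la|\le\Delta(\la)$, the right side of \eqref{upper} is at least a constant times $\Delta(\la)^{\alpha-1}=\Delta(\la)^{-d}$.

Next, off $E$ we have
$$\frac{d}{d\theta}\,\Im C\mu(e^{i\theta})=-\int\frac{d\mu(\xi)}{|e^{i\theta}-\xi|^2}.$$
On each of the $2^{n-1}$ gaps of length $3^{-n}$, the absolute value of this derivative is at least a constant times $9^n2^{-n}$. Hence $|C\mu|\gtrsim(3/2)^n$ on at least half of the middle half of the gap. There $w\gtrsim3^{-n\alpha}=(2/3)^n$. So each such gap contributes at least a constant times $3^{-n}(3/2)^{2n}(2/3)^n=2^{-n}$ to the integral in \eqref{diverge}, and the sum over all gaps diverges.
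\end{proof}

\begin{proof}[Proof of Theorem \ref{Counter}]
Let $b:=e^{-\Gamma}$. This function is outer and H\"older continuous, and $1-|b|^2\asymp\Re\Gamma$ on $\D^-$. Since $\sum_n(2/3)^nn<\infty$, the function $\log w$ is integrable, and so $b$ is non-extreme. We have $|1-e^{-z}|\le|z|$ when $\Re z\ge0$. Thus \eqref{upper} gives
\begin{equation}\label{ktest}
\int|k^b_\la(r\xi)|^2\,d\mu(\xi)\lesssim k^b_\la(\la),\qquad\la\in\D,\ 0<r\le1 .
\end{equation}

Let $f_r(z):=C\mu(rz)=\int k_{r\xi}(z)\,d\mu(\xi)$. Since $\ip{k^b_z}{k^b_\la}_{\HH(b)}=(1-\ov{b(z)}b(\la))k_z(\la)$ and $P_+(\bar b\,k_z)=\ov{b(z)}k_z$, we get
$$\|J_r^*1\|_{\HH(b)}^2=\|f_r\|_{H^2}^2-\|P_+(\bar bf_r)\|_{H^2}^2\ge\int_\T|f_r|^2(1-|b|^2)\,dm .$$
By \eqref{diverge} and Fatou's lemma, this tends to infinity as $r\to1$. By Proposition~\ref{boundary}, $\mu$ is not a Carleson measure for $\HH(b)$.

To obtain a measure carried by $\D$, choose $r_n<1$ with $\|J_{r_n}\|\ge2^n$, and let $\mu_n$ be the image of $\mu$ under $z\mapsto r_nz$. By \eqref{ktest}, the finite measure $\sum_n2^{-n}\mu_n$ satisfies the kernel test. It is not a Carleson measure, since the square of its embedding constant is at least $2^{-n}4^n$ for every $n$.
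\end{proof}

By \eqref{ktest}, this example also shows that \eqref{test1} does not imply \eqref{test2}. The opposite implication fails as well.

\begin{Example}
Let $\HH$ be the space of Cauchy integrals $C(\phi\mu)$, $\phi\in L^2(\mu)$, with norm $\|\phi\|_\mu$. This is well defined by the F.~and M.~Riesz theorem, since $\mu$ is singular. The backward shift corresponds to multiplication of $\phi$ by $\bar\xi$, so it is contractive, and $K_\la=C(k_\la\mu)$. Consider the measure $w\,dm$. For this measure, $J_r^*k_\la=C(\phi\mu)$ with
$$\phi(\xi)=\int_\T\frac{w(\zeta)\,dm(\zeta)}{(1-\bar\la\zeta)(1-r\xi\bar\zeta)}=\frac{\Gamma(r\xi)+\ov{\Gamma(\la)}}{2(1-r\bar\la\xi)},$$
while $\int|k_\la|^2w\,dm=\Re\Gamma(\la)/(1-|\la|^2)$. So \eqref{upper} says that \eqref{test2} holds. However, by \eqref{diverge}, the kernel $K_0=C\mu$ does not belong to $L^2(w\,dm)$.
\end{Example}

\section{Final Remark}

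Theorem~\ref{Core} places no restriction on the defect operators of $A$ and $B$. It does rely on the fact that $X-AXB^*$ has rank one, which we used in the Hilbert--Schmidt computation of Lemma~\ref{tests}. Some such restriction is to be expected, since the Weiss conjecture fails for observation operators with infinite dimensional range \cite{JPP}.

We have not determined for which spaces condition \eqref{test1} suffices by itself. Theorem~\ref{Counter} shows that non-extremality of $b$, even together with H\"older continuity, is not the answer. By Theorem~\ref{Main}, the question is exactly when \eqref{test1} implies \eqref{test2}.

\end{document}
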